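# The classical limit of the Schrödinger–Poisson equation for pure states in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the semiclassical Hartree equation in $\mathbb R^3$ for a single wave function, with attractive or repulsive Coulomb interaction and no cutoff. Let $f_0$ be any smooth compactly supported probability density on phase space. We prove that a random-phase superposition of coherent states distributed according to $f_0$ follows the Vlasov–Poisson dynamics on every bounded time interval, with probability at least $1-\exp(-\varepsilon^{-2/5})$. We obtain the Wigner function with its first corrector, strong convergence of the force field, and an $L^2$ approximation of the wave function. We also prove that an exceptional set is unavoidable. For every $f_0$ there are pure states with Wigner measure $f_0$ and the correct limiting energies that leave the Vlasov–Poisson solution at a positive time.

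## 1. Introduction

Let $K(x)=1/|x|$ on $\mathbb R^3$ and $\sigma=\pm1$. We compare

$$i\varepsilon\partial_t\psi=-\tfrac{\varepsilon^2}{2}\Delta\psi+\sigma(K*|\psi|^2)\psi \tag{SP}$$

with

$$\partial_tf+v\cdot\nabla_xf-\nabla V\cdot\nabla_vf=0,\qquad V=\sigma K*\rho,\quad \rho=\int f\,dv. \tag{VP}$$

Equation (SP) is globally well posed in $H^1$ and conserves mass and energy [GV]. For $0\le f_0\in C_c^\infty(\mathbb R^6)$, (VP) has a unique global smooth solution, compactly supported on bounded time intervals [Pf, LPe]. The Wigner transform of an operator $\Gamma$ is

$$W[\Gamma](x,v)=(2\pi)^{-3}\int\Gamma\big(x+\tfrac{\varepsilon y}2,x-\tfrac{\varepsilon y}2\big)e^{-iv\cdot y}dy,$$

and $W[\psi]=W[|\psi\rangle\langle\psi|]$. The question is whether $W[\psi(0)]\to f_0$ implies $W[\psi(t)]\to f(t)$.

### Previous results

*Coherent states.* For smooth interactions, Athanassoulis, Paul, Pezzotti and Pulvirenti [APPP] approximate the evolution of one coherent state in $L^2$, and Carles [Car] treats two. Cao and Carles [CC] allow singular kernels when the coupling vanishes with $\varepsilon$.

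*Mixed states.* For the Coulomb interaction, Lions and Paul [LP] and Markowich and Mauser [MM] derived (VP) in 1993 for density matrices with $\operatorname{Tr}\gamma^2\lesssim\varepsilon^3$. This forces the rank to be at least of order $\varepsilon^{-3}$. Later work on mixed states gives rates and extensions [LS, CY], and limits that are rough in velocity [BEH].

*Pure states.* In dimension three the limit is known for monokinetic data, as long as the Euler–Poisson solution stays regular [Zh, AC, GP]. Global results are known in dimension one, where the limit is a possibly non-unique weak solution [ZZM, CSZZ]. See [Ma] for a survey.

To our knowledge, no previous theorem covers three-dimensional pure states with a general smooth Wigner measure. That case underlies the Schrödinger method of Widrow and Kaiser [WK] and the classical limit of fuzzy dark matter, where $f_0$ is encoded in one wave function with random phases. Mocz et al. [Mo] test the correspondence numerically and note that a proof is lacking.

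### Results

Fix a probability density $f_0\in C_c^\infty(\mathbb R^6)$.

**Definition.** An *ensemble for $f_0$* is a family of finite sums $\psi_0=\sum_j\xi_ju_j$, indexed by $\varepsilon$. The $\xi_j$ are independent, and are either all uniform on the unit circle or all standard complex Gaussian. The $u_j$ are deterministic Schwartz functions with $\max_j\|u_j\|_2^2\lesssim\varepsilon^4$. The covariance $\gamma_0=\sum_j|u_j\rangle\langle u_j|$ satisfies

$$W[\gamma_0]=f_0+\varepsilon f^1_0+O(\varepsilon^2)\quad\text{in }\mathcal S(\mathbb R^6)$$

for some real $f_0^1\in C_c^\infty$ with integral zero.

Here are two examples, with mesh $h=\varepsilon^2$.

* **Coherent states, for any $f_0$.** For $(q,p)\in h\mathbb Z^6$, take
$$u_{q,p}=h^3\sqrt{f_0(q,p)}\,(\pi\varepsilon)^{-3/4}e^{-|x-q|^2/2\varepsilon+ip\cdot(x-q)/\varepsilon}.$$
By Poisson summation, $W[\gamma_0]=f_0*(\pi\varepsilon)^{-3}e^{-|\cdot|^2/\varepsilon}+O(\varepsilon^\infty)$. Thus $f_0^1=\frac14\Delta_{x,v}f_0$.
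* **The ansatz of [Mo, (27)].** Suppose $f_0=a^2$ with $a\in C_c^\infty$ real, and take $u_p=h^{3/2}a(x,p)e^{ip\cdot x/\varepsilon}$ for $p\in h\mathbb Z^3$. Poisson summation and Taylor expansion of $a(x+\frac{\varepsilon y}2,p)a(x-\frac{\varepsilon y}2,p)$ give $f_0^1=0$.

Let $f^1$ solve the linearized equation

$$\partial_tf^1+v\cdot\nabla_xf^1-\nabla V\cdot\nabla_vf^1=\sigma\Big(\nabla K*\int f^1dv\Big)\cdot\nabla_vf,\qquad f^1(0)=f_0^1.$$

Picard iteration along characteristics shows that $f^1$ is smooth and compactly supported on bounded time intervals. Set

$$f_*=f+\varepsilon f^1,\qquad \rho_*=\int f_*\,dv,\qquad H(t)=-\tfrac{\varepsilon^2}2\Delta+\sigma K*\rho_*(t).$$

Let $U(t,s)$ be the propagator of $i\varepsilon\partial_tu=H(t)u$. It is linear and deterministic.

**Theorem 1.** *Let $\psi_0$ be an ensemble for $f_0$, and let $T>0$. For small $\varepsilon$, the following holds with probability at least $1-\exp(-\varepsilon^{-2/5})$. Every solution of (SP) with*

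$$\|\psi(0)-\psi_0\|_2+\|\varepsilon\nabla(\psi(0)-\psi_0)\|_2\le\varepsilon^{5/4},$$

*including those with data $\psi_0$ and $\psi_0/\|\psi_0\|_2$, satisfies for all $t\in[0,T]$*

$$\|W[\psi(t)]-f(t)-\varepsilon f^1(t)\|_{H^{-4}(\mathbb R^6)}\le C\varepsilon^{11/10},\tag{1}$$

$$\|\nabla K*(|\psi(t)|^2-\rho(t))\|_2\le C\varepsilon^{3/4},\tag{2}$$

$$\|\psi(t)-U(t,0)\psi_0\|_2\le C\varepsilon^{1/10}.\tag{3}$$

*The constant $C$ depends only on $T$, $f_0$ and the ensemble.*

Thus the Wigner function converges at rate $\varepsilon$, and this rate is exact when $f^1\ne0$. Along $\varepsilon=1/n$, convergence is almost sure.

Estimate (3) is a nonlinear superposition principle: each coherent state moves linearly in the classical field, and the sum is correct including its phases. It gives an $L^2$ description of the kind in [APPP] for the Coulomb interaction at full strength.

The corresponding statement for *all* pure states is false, even when no energy is hidden in the initial data.

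**Theorem 2.** *For each $f_0$, each sign $\sigma$ and each sufficiently small $t_0>0$, there are normalized Schwartz data $\psi^\varepsilon(0)$ with*

$$\|\varepsilon\nabla\psi^\varepsilon(0)\|_2^2\to\iint|v|^2f_0,\qquad \nabla K*|\psi^\varepsilon(0)|^2\to\nabla K*\rho(0)\ \text{ in }L^2,$$

*whose solutions satisfy, in $H^{-4}$,*

$$W[\psi^\varepsilon(t)]\to\begin{cases}f(t),&0\le t<t_0,\\ \tilde f(t),&t_0<t\le2t_0.\end{cases}$$

*Here $\tilde f$ is a smooth compactly supported solution of (VP) with $\tilde f(t_0)\ne f(t_0)$.*

Other failures of the propagation of Wigner measures are discussed in [CFMS]. We do not settle the case of monokinetic WKB data after caustics, and we do not claim that the exponents in (1)–(3) are optimal.

### Method

A random wave evolved in a fixed potential does not concentrate. The difficulty is that in (SP) the potential depends on the wave. We therefore prove estimates that hold simultaneously for a whole class of potentials.

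The key is Lemma 3. It shows that all propagators generated by band-limited perturbations of Wiener norm at most $\varepsilon A$ lie, up to a negligible error, in the convex hull of $\exp(CA^2\log\frac1\varepsilon)$ bounded operators. Concentration of measure beats this number. The lemma adapts Maurey's empirical method [Pi] and randomized Hamiltonian simulation [Cam, WBC].

A deterministic bootstrap then shows that the low frequencies of the true potential stay in the class and that the high frequencies are perturbative. A cancellation in the exchange term gives (1) and (3).

## 2. Preliminaries

In Sections 2–7, $\varepsilon$ is small, times lie in $[0,T]$, and implicit constants are independent of $\varepsilon$. Inner products are antilinear in the first slot. Fix

$$L=\varepsilon^{-0.001},\quad \Lambda=\varepsilon^{-0.7},\quad A=L\varepsilon^{-0.2},\quad \beta=L^2\varepsilon^{1.3},\quad \delta=L^2\varepsilon^{0.85}.$$

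Note that $\varepsilon A\Lambda\le1$ and $\beta=\varepsilon^{3/2}AL$.

**Weighted spaces.** Let $N=1+|x|^2-\varepsilon^2\Delta$. For $m=0,1,2$, let $\mathcal H^m$ have the norm $\|u\|_{(m)}=\|N^mu\|_2$. Uniformly in $\varepsilon$, this norm is equivalent to $\sum_{|\alpha|+|\alpha'|\le2m}\|x^\alpha(\varepsilon\partial)^{\alpha'}u\|_2$. Sobolev's inequality and the spectrum of $N$ give

$$\|u\|_\infty+\|\varepsilon\nabla u\|_\infty\lesssim\varepsilon^{-3/2}\|u\|_{(2)},\qquad\|N^{-2}\|_{HS}\lesssim\varepsilon^{-3/2}.\tag{4}$$

Write $\rho_\Gamma(x)=\Gamma(x,x)$. Applying the first bound to $\Gamma(\cdot,x')$ and the second to $\Gamma=N^{-2}N^2\Gamma$, we get

$$\|\rho_\Gamma\|_1+\|\rho_\Gamma\|_2+\|\Gamma\|_{\rm tr}\lesssim\varepsilon^{-3/2}\|N^2\Gamma\|_{HS}.\tag{5}$$

**Quantization.** We use the standard semiclassical Weyl calculus [Zw, Ch. 4]. Put $Q[a]=(2\pi\varepsilon)^3\mathrm{Op}(a)$, so that $W[Q[a]]=a$. For $a$ bounded in $\mathcal S$, we have $\|N^2Q[a]\|_{HS}\lesssim\varepsilon^{3/2}$, and hence $\|Q[a]\|_{\rm tr}\lesssim1$.

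Define $Z\xi=\sum\xi_ju_j$, so that $\gamma_0=ZZ^*$. Since $N^2\gamma_0N^2=Q[a]$ with $a$ bounded in $\mathcal S$,

$$\|N^2Z\|_{\rm op}\lesssim\varepsilon^{3/2},\qquad\|N^2Z\|_{HS}\lesssim1.\tag{6}$$

If $\|B\|_{\mathcal H^2\to\mathcal H^2}\lesssim1$, then (4), (6) and duality in $\ell^2$ give

$$\Big\|\sum_j\big(|Bu_j|^2+|\varepsilon\nabla Bu_j|^2\big)\Big\|_{L^1\cap L^\infty}\lesssim1.\tag{7}$$

For $\zeta\in\mathbb R^6$, let $T_\zeta=\mathrm{Op}(e^{-i\zeta\cdot(x,v)})$. This unitary operator translates phase space by a distance $\varepsilon|\zeta|$. The Fourier transform of $W[\Gamma]$ is $\operatorname{Tr}(T_\zeta\Gamma)$, so

$$\|W[\Gamma]\|_{H^{-4}}^2=c\int|\operatorname{Tr}(T_\zeta\Gamma)|^2\langle\zeta\rangle^{-8}d\zeta\lesssim\|\Gamma\|_{\rm tr}^2.\tag{8}$$

**Splitting the interaction.** Fix a smooth radial $0\le\theta\le1$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Write $K=K_<+K_>$, where $\hat K_<(k)=4\pi\theta(k/\Lambda)|k|^{-2}$. By scaling, $|K_>|\lesssim K$ and $\|K_>\|_1\lesssim\Lambda^{-2}$. Define

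$$\|w\|_{\mathcal A}=(2\pi)^{-3}\|\hat w\|_1,\qquad \|h\|_\sharp^2=\int|\hat h(k)|^2\frac{\Lambda\,dk}{|k|^2(\Lambda^2+|k|^2)}.$$

The measure in the last integral has mass $2\pi^2$. By Cauchy–Schwarz and Plancherel,

$$\Lambda^{-1}\|K_<*h\|_{\mathcal A}+\Lambda^{-1/2}\|\nabla K_<*h\|_2+\Lambda^{1/2}\|K_>*h\|_2\lesssim\|h\|_\sharp,\tag{9}$$

$$\|h\|_\sharp\lesssim\min\big(\|h\|_1,\ \Lambda^{-1/2}\|h\|_{L^1\cap L^2}\big),\tag{10}$$

$$\|K_<*h\|_{\mathcal A}+\|\nabla K_<*h\|_2+\Lambda^2\|K_>*h\|_2\lesssim\|h\|_{L^1\cap L^2}.\tag{11}$$

Hardy's inequality gives

$$\|K*|u|^2\|_\infty\lesssim\|u\|_2\|\nabla u\|_2,\qquad\|(K*h)u\|_2\lesssim\|h\|_1\|\nabla u\|_2.\tag{12}$$

## 3. A small convex hull containing all perturbed propagators

Let $\mathcal W$ be the set of real $w\in C([0,T];\mathcal A)$ such that $\hat w(t)$ is supported in $|k|\le\Lambda$ and $\|w(t)\|_{\mathcal A}\le\varepsilon A$. Let $U_w$ be the propagator of $H+w$.

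For $m\le2$ and $|k|\le\Lambda$, Leibniz's rule gives

$$\|[N^m,H]N^{-m}\|\lesssim\varepsilon,\qquad\|[N^m,e^{ik\cdot x}]N^{-m}\|\lesssim\varepsilon\Lambda.\tag{13}$$

Since $\varepsilon A\Lambda\le1$, both $U(t,s)$ and $U_w(t,s)$ have norm at most $e^{C|t-s|}$ on $\mathcal H^m$. Define

$$\mathcal P=\{U_w(s,t)\,T_\zeta\,U_w(t,0):\ w\in\mathcal W,\ s,t\in[0,T],\ |\zeta|\le\Lambda\}.$$

This set contains every $U_w(t,0)$ and is bounded on each $\mathcal H^m$.

**Lemma 3.** *There is a deterministic finite set $\mathcal B$ of operators, uniformly bounded on $\mathcal H^2$, with $\log|\mathcal B|\lesssim A^2\log(1/\varepsilon)$ and the following property. Every $P\in\mathcal P$ is within $O(\varepsilon^{19})$ of the convex hull of $\mathcal B$, in the norm of operators $\mathcal H^2\to\mathcal H^1$.*

*Proof.* By Fourier inversion,

$$w(\tau,x)=\varepsilon A\int\cos(k\cdot x+\vartheta)\,d\mu_\tau(k,\vartheta)$$

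for probability measures $\mu_\tau$ on $\{|k|\le\Lambda\}\times[0,2\pi]$. Any missing mass is placed at $(0,\pi/2)$.

Let $n=\lceil A^2\rceil$. Divide the interval from $s$ to $t$, in either orientation, into $n$ equal steps with endpoints $t_l$. Put $a=A(t-s)/n$, so that $a^2\lesssim1/n$. The Dyson series for one step is

$$U_w(t_l,t_{l-1})=\sum_{j\ge0}\frac{(-ia)^j}{j!}\,\mathbf E D_j,$$

$$D_j=U(t_l,\tau_j)\,c_j\,U(\tau_j,\tau_{j-1})\cdots c_1\,U(\tau_1,t_{l-1}).$$

Here $\mathbf E$ is an auxiliary expectation. The times are uniform on the ordered simplex. Given the times, the functions $c_i=\cos(k_i\cdot x+\vartheta_i)$ are sampled independently from $\mu_{\tau_i}$. Set

$$S_l=\sum_{j\le100}\frac{(-ia)^j}{j!}D_j,$$

using independent samples for different $l$ and $j$.

On $\mathcal H^m$ we have $\|D_j\|\le C^{j+1}$. The first two terms of $S_l$ combine to

$$D_0-iaD_1=U(t_l,\tau_1)(1-iac_1)U(\tau_1,t_{l-1}).$$

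Because $c_1$ is real, (13) gives

$$\|1-iac_1\|_{\mathcal H^m\to\mathcal H^m}\le\sqrt{1+a^2}+C|a|\varepsilon\Lambda\le1+C/n.$$

Hence $\|S_l\|\le1+C/n$ for *every* value of the parameters, and $S_n\cdots S_1$ is uniformly bounded on $\mathcal H^m$. By independence and telescoping,

$$\|U_w(t,s)-\mathbf E(S_n\cdots S_1)\|\lesssim n|a|^{101}\lesssim A^{-99}\le\varepsilon^{19}.$$

Apply this to both propagators in $P$. Up to $O(\varepsilon^{19})$, the operator $P$ is then an average of products

$$S'_n\cdots S'_1\,T_\zeta\,S_n\cdots S_1.$$

The family of all such products does not depend on $w$; only the averaging measure does. The family has $O(n)$ real parameters, namely $s,t,\zeta$ and all the $\tau_i,k_i,\vartheta_i$. Each ranges over an interval of length $O(\Lambda)$.

As maps $\mathcal H^2\to\mathcal H^1$, the operators $U(\tau,\tau')$, $\cos(k\cdot x+\vartheta)$ and $T_\zeta$ are Lipschitz in their parameters with constant $O(1/\varepsilon)$. They are bounded on both spaces. By telescoping, the full product is $O(n/\varepsilon)$-Lipschitz for the maximum norm on the parameters. Take for $\mathcal B$ the products given by a maximal $\varepsilon^{30}$-separated set of parameters. ∎

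## 4. Estimates uniform in the potential

Call $u$ *tame* if

$$u=b+g,\qquad\|b\|_2\lesssim1,\quad\|b\|_\infty\lesssim L,\quad\|g\|_{(1)}\lesssim\beta.$$

For tame $u,u'$ we have $|uu'|\lesssim L^2+|g|^2+|g'|^2$. By (12),

$$\big\||K_>|*|uu'|\big\|_\infty\lesssim L^2\Lambda^{-2}+\beta^2/\varepsilon\lesssim L^2\varepsilon^{1.4}.\tag{14}$$

Define

$$q(v_1,v_2,v_3,v_4)=\int\bar v_1v_2\;K_>*(\bar v_3v_4)\,dx.$$

Hardy's inequality gives $|q|\lesssim\varepsilon^{-1}\prod\|v_i\|_{(1)}$. Below, $\mathbb E$ is the expectation over $\xi$ **with the operators held fixed**.

**Proposition 4.** *With probability at least $1-\exp(-\varepsilon^{-2/5})$, we have $\|\psi_0\|_{(2)}\lesssim1$ and $|\|\psi_0\|_2-1|\lesssim\beta$, and the following hold simultaneously for all $P,P_1,\dots,P_4\in\mathcal P$.*

*(a) $P\psi_0$ is tame.*

*(b) $\big\||P\psi_0|^2-\rho_{P\gamma_0P^*}\big\|_\sharp\lesssim\varepsilon^{3/2}$ and $\|W[P\psi_0]-W[P\gamma_0P^*]\|_{H^{-4}}\lesssim\beta$.*

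*(c) $|q(P_1\psi_0,\dots,P_4\psi_0)-\mathbb Eq(P_1Z\xi,\dots,P_4Z\xi)|\lesssim\varepsilon^{5/2}$.*

*Proof.* Both laws of $\xi$ are images of a standard Gaussian vector under a Lipschitz map with an absolute Lipschitz constant. They therefore satisfy, with dimension-free constants [Le],

$$\operatorname{Var}\Phi\lesssim\mathbb E|\nabla_\xi\Phi|^2,\qquad\mathbb P(\operatorname{dist}(\xi,G)>R)\le2e^{-cR^2}\quad\text{if }\mathbb P(G)\ge\tfrac12.\tag{15}$$

They also satisfy Khinchin's inequality, and

$$\mathbb E\,\bar\xi_i\xi_j\bar\xi_k\xi_l=\mathbf 1_{i=j,\,k=l}+\mathbf 1_{i=l,\,j=k}+(\mathbb E|\xi_1|^4-2)\mathbf 1_{i=j=k=l}.\tag{16}$$

In particular, $\operatorname{Var}\langle\xi,S\xi\rangle\le\|S\|_{HS}^2$ for every matrix $S$.

*Step 1: fixed operators.* Fix $B_1,\dots,B_4\in\mathcal B$ and put $b_i=B_iZ\xi$. By (7) and Khinchin's inequality,

$$\mathbb E\big(\|b_i\|_p^p+\|\varepsilon\nabla b_i\|_p^p\big)\le C_p\qquad(2\le p<\infty).$$

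The scaled Sobolev inequality with $p=3000$ gives $\mathbb E\|b_i\|_\infty\lesssim\varepsilon^{-3/p}=L$.

By (6), $\|Z^*B_1^*T_\zeta B_2Z\|_{HS}\lesssim\varepsilon^{3/2}$ for every $\zeta\in\mathbb R^6$. So $\langle b_1,T_\zeta b_2\rangle$ has variance $O(\varepsilon^3)$. Put $\Gamma=|b_2\rangle\langle b_1|-B_2\gamma_0B_1^*$. Integrating the variance against the finite measures that define our norms gives

$$\mathbb E\big(\|\rho_\Gamma\|_\sharp^2+\|W[\Gamma]\|_{H^{-4}}^2\big)\lesssim\varepsilon^3.$$

Likewise, $\|Z\xi\|_2^2$ has mean $1+O(\varepsilon^2)$ and variance $O(\varepsilon^3)$.

By (6) and the inequalities of Hölder and Young,

$$|\nabla_\xi q(b_1,\dots,b_4)|\lesssim\varepsilon^{3/2}\Lambda^{-2}\max_i\|b_i\|_6^3.$$

By (15), $q(b_1,\dots,b_4)$ therefore has standard deviation $O(\varepsilon^{2.9})$.

Markov's inequality now provides a closed set $G=G(B_1,\dots,B_4)$, of probability at least $1/2$, on which

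$$\|Z\xi\|_{(2)}\lesssim1,\qquad\|b_i\|_\infty\lesssim L,\qquad|q-\mathbb Eq|\lesssim\varepsilon^{5/2},$$

$$\big|\|Z\xi\|_2-1\big|+\|\rho_\Gamma\|_\sharp+\|W[\Gamma]\|_{H^{-4}}\lesssim\varepsilon^{3/2}.$$

*Step 2: all of $\mathcal B$.* By (15), $\xi$ is within distance $AL$ of every one of these sets, except with probability

$$2|\mathcal B|^4e^{-cA^2L^2}\le\exp(-\varepsilon^{-2/5}).$$

On that event, fix a quadruple and choose $\xi'\in G$ with $|\xi-\xi'|\le AL$. Then

$$B_i\psi_0=b_i+g_i,\qquad b_i=B_iZ\xi',\qquad\|g_i\|_{(2)}\lesssim\varepsilon^{3/2}AL=\beta.$$

So $B_i\psi_0$ is tame. The two assertions about $\psi_0$ itself follow in the same way.

Replacing the $b_i$ by $b_i+g_i$ changes $W[\Gamma]$ by $O(\beta)$ in $H^{-4}$, by (8). By (10), it changes $\rho_\Gamma$ in the $\sharp$-norm by

$$O(\Lambda^{-1/2}L\beta+\beta^2)=O(\varepsilon^{3/2}).$$

Replacing one entry at a time and using (14), it changes $q$ by $O(\beta L^2\varepsilon^{1.4})=O(\varepsilon^{5/2})$.

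*Step 3: convex combinations.* Tameness is preserved by convex combinations. The quantities $\Gamma$ and $q-\mathbb Eq$ are real-linear in each $B_i$ separately, so their bounds extend to the convex hull. The errors from Lemma 3 contribute $O(\varepsilon^{18})$, since $\|\psi_0\|_{(2)}$ and $\mathbb E\|Z\xi\|_{(2)}^4$ are bounded. ∎

We work on this event from now on, and the rest of the proof of Theorem 1 is deterministic. Since $\beta\ll\varepsilon^{5/4}$, the normalized datum satisfies the hypothesis of the theorem.

## 5. The response of the covariance

The next lemma is a weighted form of the commutator argument used for mixed states in [BPSS, LS]. Put $F(t)=Q[f_*(t)]$.

**Lemma 5.** *For $w\in\mathcal W$, let $\gamma(t)=U_w(t,0)\gamma_0U_w(0,t)$ and $Y=\gamma-F$. Then*

$$\|N^2Y(t)\|_{HS}\lesssim\varepsilon^{3/2}M(t),\qquad M(t):=\varepsilon^2+\int_0^t\|\nabla w(s)\|_2\,ds.$$

*Consequently, $\|\rho_Y\|_{L^1\cap L^2}+\|Y\|_{\rm tr}\lesssim M$.*

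*Proof.* The function $f_*$ solves (VP) up to $O(\varepsilon^2)$ in $\mathcal S$. The Weyl commutator expansion therefore gives $i\varepsilon\partial_tF=[H,F]+\varepsilon^3Q[R]$, with $R$ bounded in $\mathcal S$. Thus

$$i\varepsilon\partial_tY=[H+w,Y]+[w,F]-\varepsilon^3Q[R],\qquad\|N^2Y(0)\|_{HS}\lesssim\varepsilon^{7/2}.$$

By Duhamel's formula and the boundedness of $U_w$ on $\mathcal H^2$, it suffices to prove

$$\|N^2[w,F]\|_{HS}\lesssim\varepsilon^{5/2}\|\nabla w\|_2.\tag{17}$$

Use the variables $X=(x+x')/2$ and $y=(x-x')/\varepsilon$. The kernel of $[w,F]$ is

$$\big(w(X+\tfrac{\varepsilon y}2)-w(X-\tfrac{\varepsilon y}2)\big)\,\Phi(X,y),$$

with $\Phi$ bounded in $\mathcal S$. Multiplication by $x$ and the operator $\varepsilon\partial_x=\frac\varepsilon2\partial_X+\partial_y$ preserve this property of $\Phi$.

The first factor has $L^2_X$ norm at most $\varepsilon|y|\|\nabla w\|_2$. Its $\varepsilon\partial_x$-derivatives of order $j\ge1$ have $L_X^2$ norm at most $\varepsilon(\varepsilon\Lambda)^{j-1}\|\nabla w\|_2$. Since $dx\,dx'=\varepsilon^3dX\,dy$, this proves (17). The last assertion follows from (5). ∎

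## 6. The nonlinear bootstrap

Let $\psi$ be as in Theorem 1. Define

$$d=|\psi|^2-\rho_*,\qquad w=\sigma K_<*d,\qquad z=\sigma K_>*d,$$

$$\varphi(t)=U_w(t,0)\psi_0,\qquad r=\psi-\varphi.$$

Then $i\varepsilon\partial_t\psi=(H+w+z)\psi$, and

$$i\varepsilon\partial_tr=(H+w+z)r+z\varphi.\tag{18}$$

We claim that, on $[0,T]$,

$$\|w(t)\|_{\mathcal A}\le\varepsilon A,\qquad\|r(t)\|_2\le\delta.\tag{19}$$

Both quantities are continuous in time. Suppose (19) holds on $[0,t_1]$. Freezing $w$ after $t_1$ gives an element of $\mathcal W$, so Proposition 4 and Lemma 5 apply on $[0,t_1]$.

**Decomposition of the density.** Write the tame function $\varphi(t)$ as $b+g$. Then

$$d=(|\varphi|^2-\rho_\gamma)+\rho_Y+e,\qquad e=|\psi|^2-|\varphi|^2=e_1+e_2,$$

where $e_1=2\operatorname{Re}(\bar br)$ and $e_2=2\operatorname{Re}(\bar gr)+|r|^2$. These terms satisfy

$$\big\||\varphi|^2-\rho_\gamma\big\|_\sharp\lesssim\varepsilon^{3/2},\qquad\|\rho_Y\|_{L^1\cap L^2}\lesssim M,$$

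$$\|e_1\|_1\lesssim\delta,\qquad\|e_1\|_2\lesssim L\delta,\qquad\|e_2\|_1\lesssim\delta^2\le\varepsilon^{3/2}.$$

We apply (9) and (10) to $|\varphi|^2-\rho_\gamma$ and $e_2$, and (11) to $\rho_Y$ and $e_1$.

**Low frequencies.** First,

$$\|\nabla w\|_2\lesssim\Lambda^{1/2}\varepsilon^{3/2}+M+L\delta.$$

Gronwall's lemma gives

$$\|\nabla w\|_2+M\lesssim L\delta.\tag{20}$$

It follows that

$$\|w\|_{\mathcal A}\lesssim\Lambda\varepsilon^{3/2}+L\delta\lesssim\varepsilon^{0.8}=\varepsilon A/L.\tag{21}$$

**High frequencies.** Similarly,

$$\|z\|_2\lesssim\Lambda^{-1/2}\varepsilon^{3/2}+\Lambda^{-2}L\delta\lesssim\varepsilon^{1.85}.$$

Since $|d|\lesssim L^2+|g|^2+|r|^2$, we also have the pointwise bound

$$|z|\lesssim L^2\Lambda^{-2}+K*(|g|^2+|r|^2).\tag{22}$$

Let $u=b'+g'$ be any tame function. We use the $L^2$ bound for $zb'$, and (22) with (12) for $zg'$:

$$\|zu\|_2\lesssim L\varepsilon^{1.85}+L^2\Lambda^{-2}\beta+\delta^2\beta/\varepsilon\lesssim L\varepsilon^{1.85}.\tag{23}$$

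Because $H+w+z$ is self-adjoint, (18) yields

$$\|r(t)\|_2\le\varepsilon^{5/4}+\varepsilon^{-1}\int_0^t\|z\varphi\|_2\,ds\lesssim L\varepsilon^{0.85}=\delta/L.\tag{24}$$

Since $L\to\infty$, (21) and (24) strictly improve (19). At $t=0$ we have $\varphi=\psi_0$ and $\|r\|_2\le\varepsilon^{5/4}$, and the identity belongs to $\mathcal P$. So the proof of (21) applies at $t=0$ without any assumption on $w$. By continuity, (19)–(24) hold on all of $[0,T]$.

**Proof of (2).** Since $0\le|k|^2\hat K_>\le4\pi$,

$$\|\nabla z\|_2^2\lesssim\Big|\int zd\Big|\lesssim\|z\varphi\|_2+\|z\|_2+\delta^2\|z\|_\infty.$$

By (22) and (12), $\|z\|_\infty\lesssim\varepsilon^{-1}\delta(1+\|\varepsilon\nabla\psi\|_2)$. As $\delta^3/\varepsilon\le\varepsilon^{3/2}$, we obtain

$$\|\nabla z\|_2^2\lesssim\varepsilon^{3/2}(1+\|\varepsilon\nabla\psi\|_2).\tag{25}$$

The conserved energy is

$$\tfrac12\|\varepsilon\nabla\psi\|_2^2+\tfrac\sigma{8\pi}\|\nabla K*|\psi|^2\|_2^2.$$

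By (20) and (25) at time zero, it is $O(1)$. The same estimates at time $t$ then give $\|\varepsilon\nabla\psi\|_2^2\lesssim1+\varepsilon^{3/2}\|\varepsilon\nabla\psi\|_2$, for either sign. Hence the kinetic energy is bounded and $\|\nabla z\|_2\lesssim\varepsilon^{3/4}$. Together with (20) and $\|\rho_*-\rho\|_{L^1\cap L^2}\lesssim\varepsilon$, this proves (2).

## 7. The exchange cancellation

To control phases, we need the potential to accuracy $o(\varepsilon)$, which is better than (20). We show that $r$ affects observables by much less than its norm.

**Lemma 6.** *For $t\in[0,T]$ and $|\zeta|\le\Lambda$,*

$$|\langle\psi(t),T_\zeta\psi(t)\rangle-\langle\varphi(t),T_\zeta\varphi(t)\rangle|\lesssim L^4\varepsilon^{5/4}.$$

*Proof.* Define the unitary operator $\Omega(s)=U_w(s,t)T_\zeta U_w(t,s)$. Set $\chi_+=\Omega^*\varphi$ and $\chi_-=\Omega\varphi$. Both solve the linear equation with Hamiltonian $H+w$. Both have the form $P\psi_0$ with $P\in\mathcal P$, so they are tame. Put

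$$I(s)=\langle\chi_+(s),r(s)\rangle+\langle r(s),\chi_-(s)\rangle.$$

The difference to be estimated is $I(t)+O(\delta^2)$, and $|I(0)|\lesssim\varepsilon^{5/4}$. So it suffices to show $|\varepsilon I'|\lesssim L^4\varepsilon^{9/4}$. By (18),

$$i\varepsilon I'=\langle\varphi,[\Omega,z]\varphi\rangle+\langle z\chi_+,r\rangle-\langle r,z\chi_-\rangle.$$

By (23), the last two terms are $O(L^3\varepsilon^{2.7})$.

Write $\sigma z=K_>*(|\varphi|^2+e-\rho_*)$. Since $\rho_*$ is bounded in $\mathcal S$, we have $K_>*\rho_*=O(\varepsilon^\infty)$ in $L^2\cap L^\infty$. By (14), the contribution of $e$ is

$$\Big|\int e\;K_>*(\bar\chi_+\varphi-\bar\varphi\chi_-)\Big|\lesssim\delta L^2\varepsilon^{1.4}=L^4\varepsilon^{9/4}.$$

There remains $q(\chi_+,\varphi,\varphi,\varphi)-q(\varphi,\chi_-,\varphi,\varphi)$. Proposition 4(c) replaces it, up to $O(\varepsilon^{5/2})$, by its expectation with $w$ frozen.

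Put $\varphi_j=U_w(s,0)u_j$, and let $X[\Gamma]$ be the operator with kernel $K_>(x-x')\Gamma(x,x')$. By (16), the expectation equals

$$\operatorname{Tr}\big([\Omega,K_>*\rho_\gamma]\gamma\big)+\operatorname{Tr}\big(\Omega\,[X[\gamma],\gamma]\big)+(\mathbb E|\xi_1|^4-2)\sum_j\big\langle\varphi_j,[\Omega,K_>*|\varphi_j|^2]\varphi_j\big\rangle.$$

We bound these three terms in turn.

*The direct term.* By (7), $\|\rho_\gamma\|_\infty\lesssim1$. Cauchy–Schwarz in $j$, followed by (11) and (20), bounds this term by

$$C\|K_>*\rho_\gamma\|_2\lesssim\Lambda^{-2}L\delta=L^3\varepsilon^{9/4}.$$

*The exchange term.* Hardy's inequality in $x$ gives $\|X[\Gamma]\|_{HS}\lesssim\varepsilon^{-1}\|N\Gamma\|_{HS}$. We have $\|N^2F\|_{HS}\lesssim\varepsilon^{3/2}$ and $\|N^2Y\|_{HS}\lesssim\varepsilon^{3/2}L\delta$. Therefore

$$\big\|[X[\gamma],\gamma]-[X[F],F]\big\|_{\rm tr}\lesssim\varepsilon^2L\delta=L^3\varepsilon^{2.85}.$$

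Fourier inversion of $K_>$ shows that $X[F]=\varepsilon^2\mathrm{Op}(a)$, where

$$a(x,v)=4\pi\int\frac{1-\theta(p/(\varepsilon\Lambda))}{|p|^2}\,f_*(s,x,v-p)\,dp.$$

This symbol and all its derivatives are uniformly bounded. By the Weyl calculus, $[X[F],F]=\varepsilon^3Q[c]$ with $c$ bounded in $\mathcal S$. Its trace norm is $O(\varepsilon^3)$.

*The diagonal term.* By (12) and (6), it is at most

$$C\varepsilon^{-1}\max_j\|u_j\|_2^2\sum_j\|\varphi_j\|_{(1)}^2\lesssim\varepsilon^3.$$

All contributions are $O(L^4\varepsilon^{9/4})$, as required. ∎

**Proof of (1) and (3).** Lemma 6 with $\zeta=(k,0)$ gives $|\hat e(k)|\lesssim L^4\varepsilon^{5/4}$ for $|k|\le\Lambda$. We use this for $|k|\le\Lambda_1:=\varepsilon^{-4/15}$, and the decomposition $e=e_1+e_2$ for larger $|k|$:

$$\|\nabla K_<*e\|_2\lesssim\Lambda_1^{1/2}L^4\varepsilon^{5/4}+\Lambda_1^{-1}L\delta+\Lambda^{1/2}\delta^2\lesssim L^4\varepsilon^{67/60}\le\varepsilon^{1.11}.$$

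Since $\Lambda^{1/2}\varepsilon^{3/2}=\varepsilon^{1.15}$, the low-frequency estimate of Section 6 improves to $\|\nabla w\|_2\lesssim\varepsilon^{1.11}+M$. Gronwall's lemma gives

$$\|\nabla w\|_2+M\lesssim\varepsilon^{1.11}.\tag{26}$$

Now decompose

$$W[\psi]-f_*=(W[\psi]-W[\varphi])+(W[\varphi]-W[\gamma])+W[Y].$$

For the first term, use (8) with Lemma 6 when $|\zeta|\le\Lambda$, and the trivial bound $O(\delta)$ otherwise. This gives $O(L^4\varepsilon^{5/4}+\delta/\Lambda)$ in $H^{-4}$. The second term is $O(\beta)$ by Proposition 4(b). The third is $O(M)$ by Lemma 5. This proves (1).

Finally, $U(s,0)\psi_0$ is tame, so its $L^3$ norm is $O(L)$. By Duhamel's formula, Sobolev's inequality and (26),

$$\|\varphi(t)-U(t,0)\psi_0\|_2\le\varepsilon^{-1}\int_0^t\|w\|_6\,\|U(s,0)\psi_0\|_3\,ds\lesssim L\varepsilon^{0.11}.$$

Together with $\|r\|_2\le\delta$, this proves (3) and completes the proof of Theorem 1. ∎

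## 8. Proof of Theorem 2

We build smooth solutions of (VP) in which part of the mass focuses into many microscopic clusters at time $t_0$ and scatters there. Theorem 1 then transfers them to (SP). Notation in this section is independent of Sections 2–7, and $E=-\sigma\nabla K*\rho$.

We use two results of Loeper [Lo]. Weak solutions of (VP) with bounded spatial density are unique. For densities of equal mass,

$$\|\nabla K*(\rho_1-\rho_2)\|_2\lesssim\max_i\|\rho_i\|_\infty^{1/2}\,W_2(\rho_1,\rho_2),\tag{27}$$

where $W_2$ is the Wasserstein distance.

### 8.1 A dispersion estimate

The following is a many-cluster version of the argument of Bardos and Degond [BD].

**Lemma 7.** *For each $R$ there is $\kappa>0$ with the following property. Let $0<\lambda\le1$ and $m,\nu,S\ge0$, with $m+\nu S\le\kappa$. Let $0\le h\in C_c^\infty$ be supported in $|v|\le R$. Suppose that $h_\pm(y,v)=h(y\pm\lambda v,v)$ satisfy $|h_\pm|+|\nabla_vh_\pm|\le\mu(y)$, where*

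$$\int_{B(x,r)}\mu\le\mathfrak m(r):=m\lambda+\nu\min(r^3,1)\qquad\text{for all }x,r.$$

*Then, for $|t|\le S$ and $\tau=\lambda+|t|$, the solution of (VP) with datum $h$ obeys*

$$\|\rho\|_\infty\lesssim\frac{m\lambda}{\tau^3}+\nu,\qquad\|E\|_\infty\lesssim\frac{m\lambda}{\tau^2}+\nu,\qquad\|\nabla E\|_\infty\lesssim\frac{m\lambda}{\tau^3}+\frac\nu\tau.$$

*The constants depend only on $R$.*

*Proof.* By time reversal, assume $t\ge0$. Let $X(t;y,v)$ be the characteristic starting at $(y+\lambda v,v)$, and put $J=\partial_vX$. Let $[\cdot]$ denote the $C^{1/2}$ seminorm, taken in $v$ for $J$. We bootstrap the bound

$$\|X-y-\tau v\|_\infty+\|J-\tau I\|_\infty+\sup_y[J]\le\tau/2.\tag{28}$$

The left side is continuous in time and vanishes at $t=0$.

Under (28), $v\mapsto X$ is a diffeomorphism whose inverse has Lipschitz constant at most $2/\tau$. Let $\rho_y$ be the image of $h_+(y,v)dv$ under this map. It is supported in $B(y,(R+1)\tau)$, and changing variables gives

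$$\|\rho_y\|_\infty+\tau^{1/2}[\rho_y]\lesssim\mu(y)\tau^{-3}.$$

Since $\rho=\int\rho_y\,dy$,

$$\|\rho\|_\infty+\tau^{1/2}[\rho]\lesssim\tau^{-3}\mathfrak m(\tau),\qquad\int_{B(x,r)}\rho\lesssim\mathfrak m(r)\quad(r\ge\tau).$$

Split the Coulomb integrals into a ball of radius $\tau$ and dyadic shells of radii $r=2^j\tau$. With the Schauder estimate $[\nabla E]\lesssim[\rho]$, this gives

$$\|E\|_\infty\lesssim\sum_r\frac{\mathfrak m(r)}{r^2}\lesssim\frac{m\lambda}{\tau^2}+\nu,$$

$$\|\nabla E\|_\infty+\tau^{1/2}[\nabla E]\lesssim\sum_r\frac{\mathfrak m(r)}{r^3}\lesssim\frac{m\lambda}{\tau^3}+\frac\nu\tau.$$

Now $\ddot X=E(X)$ and $\ddot J=\nabla E(X)J$. Both right sides are $O(m\lambda\tau^{-2}+\nu)$, and so is the $C^{1/2}_v$ seminorm of the second. Integrating twice bounds the left side of (28) by $Ct(m+\nu S)$. This closes the bootstrap when $\kappa$ is small. ∎

### 8.2 One cluster scatters nontrivially

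**Lemma 8.** *Given $\eta>0$, there is a probability density $g\in C_c^\infty(\mathbb R^6)$ such that the following holds for all small $m>0$. Let $G$ solve (VP) with $G(0)=mg$, and let $\pi(s)$ be the velocity marginal of $G(s)/m$. Then $\pi(s)$ has weak limits $\pi_\pm$ as $s\to\pm\infty$. They are supported in $|v|\le2\eta$, and $\pi_+\ne\pi_-$.*

*Proof.* Let $\mathbf e_1,\mathbf e_2$ be coordinate vectors. Take for $g$ the average of two translates of a narrow radial bump in $\mathbb R^6$, centered at $\pm\frac12(\mathbf e_2,\eta\mathbf e_1)$.

Lemma 7 with $\lambda=1$ and $\nu=0$ gives $\|E(s)\|_\infty\lesssim m(1+|s|)^{-2}$ for all $s$. Velocities therefore converge along characteristics and change by $O(m)$. This gives the limits and their support.

Let $a(v)=v_1v_2$. Then

$$\frac1m\int a\,d(\pi_+-\pi_-)=\int_{\mathbb R}\iint\nabla a(v)\cdot\frac{E(s,x)}m\,\frac{G(s,x,v)}m\,dx\,dv\,ds.$$

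As $m\to0$, $G(s)/m$ converges uniformly to $g(x-sv,v)$ for each $s$, with uniformly bounded support. The inner integral is $O((1+|s|)^{-2})$, so dominated convergence applies.

Write $y=x-x'$ and $u=v-v'$, and let $y^\perp$ be the component of $y$ orthogonal to $u$. We have

$$\int_{\mathbb R}\frac{y+su}{|y+su|^3}\,ds=\frac{2y^\perp}{|u||y^\perp|^2}.$$

After symmetrization, the limit as $m\to0$ is therefore the absolutely convergent integral

$$\sigma\int\frac{u_2y_1^\perp+u_1y_2^\perp}{|u||y^\perp|^2}\,g(x,v)g(x',v')\,dx\,dv\,dx'dv'.$$

The contribution of each bump paired with itself vanishes, by the reflection $(y_1,u_1)\mapsto(-y_1,-u_1)$. In the cross terms, $(y,u)$ is close to $\pm(\mathbf e_2,\eta\mathbf e_1)$, where the fraction equals $1$. So the limit is nonzero if the bump is narrow enough. ∎

### 8.3 Many clusters

Choose a ball of radius $3\eta$ in phase space on which $f(t)\ge c>0$ for all small $t$. Let $\chi$ be a smooth probability density supported in the concentric ball of radius $\eta$. Take $g$ from Lemma 8. For small $m$ and $t_0$, the function

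$$h^\flat=f(t_0)-m\,\chi*_v\pi_-$$

is nonnegative, smooth and compactly supported. Its $C^1$ norm and support are bounded uniformly in $m$ and $t_0$.

Let $\lambda=1/n$. Choose points $(x_j,v_j)_{j\le n}$ in a fixed compact set, with empirical measure converging to $\chi$ and with $|x_i-x_j|\gtrsim n^{-1/3}$ for $i\ne j$. This is possible because the spatial marginal of $\chi$ is bounded. Indeed, a cube of side $\ell$ needs $O(1+n\ell^3)$ points, which fit on a grid of mesh $c'n^{-1/3}$, and we let $\ell\to0$ slowly.

Let $f^n$ be the smooth solution of (VP), of mass one, with

$$f^n(t_0,x,v)=h^\flat(x,v)+\sum_{j=1}^nm\lambda^{-2}g\Big(\frac{x-x_j}\lambda,\,v-v_j\Big).$$

Apply Lemma 7 with time origin $t_0$ and

$$\mu=C\mathbf 1_{B(0,C)}+Cm\lambda^{-2}\sum_j\mathbf 1_{B(x_j,C\lambda)}.$$

The separation of the $x_j$ gives $\int_{B(x,r)}\mu\lesssim m\lambda+\min(r^3,1)$. So the lemma applies with $S=t_0$ once $m$ and $t_0$ are small, independently of $n$. Fix such $m$ and $t_0$. On $[0,2t_0]$, with $\tau=\lambda+|t-t_0|$, we get

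$$\|\rho^n\|_\infty\lesssim1+\frac\lambda{\tau^3},\qquad\|E^n\|_\infty\lesssim1+\frac\lambda{\tau^2},\qquad\|\nabla E^n\|_\infty\lesssim\frac1\tau+\frac\lambda{\tau^3}.\tag{29}$$

In particular, the supports are uniformly bounded. By compactness, a subsequence converges weakly at every $t\ne t_0$ to a limit $f^\infty$, and the fields converge locally uniformly. Thus $f^\infty$ solves (VP) on each side of $t_0$. Its spatial density is uniformly bounded up to $t_0$. We now identify its two traces at $t_0$.

Fix $S>1$ and consider the times $|t-t_0|\le S\lambda$. Follow the background and each cluster along the characteristics of $E^n$. Cluster $j$ stays within $O(S\lambda)$ of $x_j$. The background has bounded density, so it creates a field $O(1)$. For large $n$, the field of the other clusters on cluster $j$ is at most

$$C\sum_{i\ne j}\frac\lambda{|x_i-x_j|^2}\lesssim1.$$

Use the variables $s=(t-t_0)/\lambda$, $y=(x-x_j)/\lambda-sv_j$ and $v-v_j$, and multiply the density by $\lambda^2$. Cluster $j$ then solves (VP) with datum $mg$ and an additional force $O(\lambda)$. Its spatial density is bounded.

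Let $D(s)$ be the mean square distance between its characteristics and those of $G$. The Lipschitz bound on the field of $G$, together with (27), gives $|D'|\le C_S(D+\lambda^2)$. Hence $D(\pm S)\to0$ as $n\to\infty$, uniformly in $j$.

Background particles starting at distance at least $\lambda^{1/2}$ from all the $x_j$ feel a field $O(1)$ during this interval. The other background particles have total mass $O(\lambda^{1/2})$. We conclude that

$$f^n(t_0\pm S\lambda)\rightharpoonup h^\flat+m\,\chi*_v\pi(\pm S).$$

By (29), every characteristic moves by $O(S^{-1}+t')$ in phase space between the times $t_0\pm S\lambda$ and $t_0\pm t'$. Let $n\to\infty$, then $t'\to0$ and $S\to\infty$. This gives

$$f^\infty(t_0-)=f(t_0),\qquad f^\infty(t_0+)=h^\flat+m\,\chi*_v\pi_+.$$

The second trace is a smooth compactly supported probability density. Let $\tilde f$ be the solution of (VP) with this value at $t_0$. Then

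$$\tilde f(t_0)-f(t_0)=m\,\chi*_v(\pi_+-\pi_-)\ne0,$$

because the Fourier transforms of both factors are analytic and not identically zero.

By Loeper's uniqueness theorem, $f^\infty=f$ before $t_0$ and $f^\infty=\tilde f$ after $t_0$. The supports are uniformly bounded, so convergence holds in $H^{-4}$, and the kinetic energies converge at $t=0$. The densities $\rho^n(0)$ are uniformly bounded, so $E^n(0)\to E(0)$ in $L^2$.

### 8.4 Transfer to pure states

For each fixed $n$, apply Theorem 1 on $[0,2t_0]$ to the coherent-state ensemble for $f^n(0)\in C_c^\infty$. By (6) and (16), $\|\varepsilon\nabla\psi_0\|_2^2$ has mean $\iint|v|^2f^n(0)+O_n(\varepsilon)$ and variance $O_n(\varepsilon^3)$.

Hence there is $\varepsilon_n>0$ such that, for each $\varepsilon\le\varepsilon_n$, some normalized Schwartz datum has the following properties:

* its Wigner function stays within $1/n$ of $f^n$ in $H^{-4}$ on $[0,2t_0]$;
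* its initial kinetic energy is within $1/n$ of that of $f^n$;
* its initial field is within $1/n$ of $E^n(0)$ in $L^2$.

Take $\varepsilon_n$ strictly decreasing to zero, and use these data for $\varepsilon_{n+1}<\varepsilon\le\varepsilon_n$. The resulting family has all the properties stated in Theorem 2. ∎
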